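\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbf{k}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}

\title{Triple-exponential upper and lower bounds\\ in the differential Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many times a system of polynomial PDEs must be differentiated before its consistency becomes a question of commutative algebra. For systems of order $h$ and fixed degree $d\geqslant 2$, in $n$ unknowns and $m$ commuting derivations, the answer is $2^{(n+h)^{2^{\Theta(m)}}}$ once $m$ and $n/m$ exceed an absolute constant. The upper bound is explicit and holds for all values of the parameters. It also applies to all consequences of order at most $h$ and to the degree of the Zariski closure of the solution set. We further show that the consistency problem is elementary and is hard for nondeterministic double-exponential time.

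The earlier upper bounds grow like the Ackermann function of $m$, and the earlier lower bounds are at most double-exponential. Our upper bound comes from completing the system one derivation at a time in generic curvilinear coordinates. Our lower bounds come from defining polynomials of double-exponential degree by small systems of PDEs.
\end{abstract}

\noindent\emph{Keywords:} Polynomial differential equations; differential Nullstellensatz; differential elimination; computational complexity

\section{Introduction}

A basic task of differential elimination is to decide whether a system $F=0$ of polynomial PDEs is consistent, that is, has a solution in some differential field. Decomposition algorithms such as Rosenfeld--Gr\"obner \citep{BLOP} do this by alternating differentiation and algebraic elimination. The amount of differentiation that the problem requires can be measured without reference to an algorithm. Let $F^{(B)}$ be the set of derivatives of order at most $B$ of the elements of $F$. The system is inconsistent if and only if $1\in(F^{(B)})$ for some $B$. The effective differential Nullstellensatz, a problem going back to \citet{Seidenberg}, asks for the size of $B$ in terms of the number $m$ of derivations, the number $n$ of unknowns, the order $h$, and the degree $d$.

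For $m=1$, elementary bounds were given by \citet{Grigoriev}, \citet{DJS}, and \citet{OPV}; the last two are double-exponential. The first bound for arbitrary $m$ is due to \citet{GKOS}. It was improved by \citet{GKO} and \citet{GLS}, using the work of \citet{Pierce} on differential kernels. These bounds for arbitrary $m$ rest on lengths of antichain sequences, and they are not primitive recursive in $m$. The same is true of the bound of \citet{FLS} for the degree of the Zariski closure of the solution set, and of the bound of \citet{GOP} for the orders in Rosenfeld--Gr\"obner. The known lower bounds are far smaller. There are inconsistent systems that need $d^{mn}$ differentiations \citep{GKO}. Linear systems with constant coefficients give double-exponential lower bounds for membership and for Rosenfeld--Gr\"obner \citep{MM,GKO,GOP}.

In this paper, we show that the true growth is triple-exponential. Suppose that $\nu$ distinct derivatives of the unknowns occur in $F$, so that $\nu\leqslant n\binom{h+m}{m}$. We prove in Theorem~\ref{thm:upper} that
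\begin{equation}\label{eq:B}
B=2^{(n+h+1)^{7m3^m}}\cdot d^{\,\nu}
\end{equation}
differentiations suffice to find all consequences of $F$ of order at most $h$. The same number bounds the degree of the variety defined by these consequences, and so it bounds the number of solutions when that is finite. For every fixed $m$, the bound is single-exponential in $n$ and $h$.

In the other direction, Theorem~\ref{thm:lower} gives inconsistent quadratic systems that need more than
\[
2^{(n+h)^{2^{m/3-O(1)}}}
\]
differentiations, and a lower bound of the same size for the degree. Thus \eqref{eq:B} has the right form. The exponent of $d$ is within one of the best possible (Remark~\ref{rem:d}). Finally, we prove that consistency over $\Q$ is decidable in triple-exponential space and is $2$-NEXPTIME-hard (Theorem~\ref{thm:complexity}). The hardness result applies to every elimination algorithm. We do not determine the exact complexity class, and our upper bounds do not concern the intermediate steps of Rosenfeld--Gr\"obner.

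Section~\ref{sec:background} fixes the notation. In Section~\ref{sec:kernels}, we show that a differential kernel of double-exponential length gives rise to a solution. In Section~\ref{sec:upper}, we extract such a kernel from a zero of $F^{(B)}$ and prove the upper bound. Section~\ref{sec:lower} contains the lower bound, and Section~\ref{sec:complexity} contains the results on complexity.

\section{Background on differential algebra}\label{sec:background}

We refer to \citet{Kolchin} for the general theory. Throughout, $m,n,h,d\geqslant1$, and $\K$ is a field of characteristic zero with commuting derivations $\Delta=\{\partial_1,\dots,\partial_m\}$. For $0\leqslant i\leqslant m$, let $\Delta_i=\{\partial_1,\dots,\partial_i\}$, and let $\Theta_i$ be the set of monomials in $\Delta_i$. We write $\partial^\alpha=\partial_1^{\alpha_1}\cdots\partial_m^{\alpha_m}$; the order of this operator is $|\alpha|=\alpha_1+\dots+\alpha_m$.

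Let $\K\{Y\}$ be the ring of differential polynomials in $Y=\{y_1,\dots,y_n\}$. The derivatives of order at most $r$ generate a subring $\K\{Y\}_r$. For $F\subseteq\K\{Y\}$, we write $(F)$, $[F]$, and $\{F\}=\sqrt{[F]}$ for the ideal, the differential ideal, and the radical differential ideal generated by $F$. The system $F$ is consistent if and only if $1\notin[F]$. The \emph{degree} of an affine variety is the sum of the degrees of its irreducible components over the algebraic closure.

\begin{definition}
A \emph{differential kernel of length $r$} is a prime ideal $\p\subset\K\{Y\}_r$ such that $\partial_l(\p\cap\K\{Y\}_{r-1})\subseteq\p$ for all $l$.
\end{definition}

This is the notion used by \citet{GLS}, expressed through $\p$ instead of its residue field.

If $L$ is a $\Delta_i$-field, then $L[\Delta_i]$ denotes the ring of linear differential operators over $L$, with composition as the product. We identify a row $\lambda\in L[\Delta_i]^p$ with the linear homogeneous differential polynomial $\lambda(w)=\sum_j\lambda_j(w_j)$ in $w=(w_1,\dots,w_p)$.

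\section{Realization of differential kernels}\label{sec:kernels}

From now on, let
\[
R=(n+h+1)^{3^m}-1.
\]

\begin{theorem}\label{thm:kernel}
For every differential kernel $\p$ of length $R$, there is a prime differential ideal $\mathfrak P\subset\K\{Y\}$ such that $\mathfrak P\cap\K\{Y\}_h=\p\cap\K\{Y\}_h$.
\end{theorem}

For one derivation, every kernel can be prolonged indefinitely \citep{Lando}. We will prolong $\p$ indefinitely in the direction $\partial_1$, then in the direction $\partial_2$, and so on. At each step we keep only the equations of low order in the current direction. The difficulty is to remain a kernel in the other directions. To achieve this, we use generic coordinates, which can be varied by arbitrary functions. The variations supply additional derivations that preserve $\p$.

\begin{lemma}\label{lem:generic}
In proving Theorem~\ref{thm:kernel}, we may assume the following. The field $\K$ contains elements $t_1,\dots,t_m$ such that $(\partial_it_j)$ is the identity matrix. For every $l$ and every monomial $\phi$ in $t_1,\dots,t_{l-1}$, there is a derivation $\delta_{l,\phi}$ of $\K\{Y\}$ that commutes with $\Delta$ and satisfies
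\[
\delta_{l,\phi}\K\subseteq\K,\qquad \delta_{l,\phi}\,y_j=\phi\,\partial_ly_j,\qquad \delta_{l,\phi}(\p\cap\K\{Y\}_{R-1})\subseteq\p .
\]
Moreover, $\delta_{l,1}=\partial_l$.
\end{lemma}

\begin{proof}
Let $\K'=\K\langle t_1,\dots,t_m\rangle$, where the $t_j$ are differential indeterminates. Let $\partial_1',\dots,\partial_m'$ be the $\K'$-linear combinations of $\Delta$ for which $(\partial'_it_j)$ is the identity matrix. A $\K'$-linear combination of $\Delta$ is determined by its values on the $t_j$, so the $\partial_i'$ commute. The ring $\K'\{Y\}$ is also the ring of differential polynomials for the $\partial'_i$, with the same filtration by order. Since $\K'/\K$ is purely transcendental, $\p'=\K'\p$ is prime. It is a kernel for the $\partial_i'$.

Given $l$ and $\phi\neq1$, let $\varepsilon$ be the derivation of $\K'\{Y\}$ that vanishes on $\K\{Y\}$, commutes with $\Delta$, sends $t_l$ to $\phi$, and sends the other $t_j$ to $0$. It preserves $\K'$ and $\p'$. The commutator $[\varepsilon,\partial'_i]$ is a $\K'$-linear combination of $\Delta$. Evaluating it on the $t_j$ gives
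\[
[\varepsilon,\partial_i']=-(\partial_i'\phi)\,\partial_l'=[\phi\,\partial_l',\partial_i'].
\]
Hence $\delta_{l,\phi}=\phi\,\partial'_l-\varepsilon$ has the required properties, and so does $\delta_{l,1}=\partial_l'$.

An ideal of $\K'\{Y\}$ that is closed under the $\partial_i'$ is closed under $\Delta$. So if $\mathfrak P'$ satisfies the theorem for $\p'$, then $\mathfrak P'\cap\K\{Y\}$ satisfies it for $\p$.
\end{proof}

We make these assumptions for the rest of the section. The derivations $\delta_{l,\phi}$ will produce linear systems whose linear parts are closed under the substitutions $w\mapsto t_jw$. For such systems, the number of differentiations needed to test consistency does not depend on the order. The proof of part (b) below is modeled on the saturation of lattices of \citet{GL}.

\begin{lemma}\label{lem:linear}
Let $L\supseteq\K$ be a $\Delta_i$-field.
\begin{enumerate}
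\item[(a)] Let $0\leqslant j\leqslant i$, and let $M\subseteq L[\Delta_i]^p$ be a left $L[\Delta_j]$-submodule that is closed under right multiplication by $t_1,\dots,t_j$. Then $M$ is generated by its elements that do not involve $\partial_1,\dots,\partial_j$.
\item[(b)] Let $i\geqslant 1$, and let $V$ be an $L$-space of $\Delta_i$-polynomials of degree at most one in $w_1,\dots,w_p$. Suppose that $V$ is closed under $\Delta_{i-1}$ and that the set of its linear parts is closed under right multiplication by $t_1,\dots,t_i$. If $1\notin V+\partial_iV+\dots+\partial_i^pV$, then $V$ has a common zero in $L^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $z_a\colon\lambda\mapsto\lambda t_a-t_a\lambda$ is formal differentiation with respect to $\partial_a$. An $L$-space of operators is closed under $z_a$ if and only if it is closed under right multiplication by $t_a$.

(a) Write $\lambda\in M$ as $\sum\partial^\alpha u_\alpha$, where $\partial^\alpha\in\Theta_j$ and the $u_\alpha$ do not involve $\Delta_j$. If $|\alpha|$ is maximal, then $u_\alpha=z^\alpha\lambda/\alpha!\in M$. Subtract $\partial^\alpha u_\alpha$ and repeat.

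(b) Write $\partial=\partial_i$ and $z=z_i$. For an $L$-space $G$, put $G_e=G+\partial G+\dots+\partial^eG$. This is an $L$-space, and it is closed under $z$ if $G$ is.

Every nonzero $\lambda\in L[\partial]^p$ can be written as
\begin{equation}\label{eq:split}
\lambda=P_1u_1+\dots+P_qu_q,\qquad q\leqslant p,\quad u_j\in L^p,
\end{equation}
with nonzero $P_j\in L[\partial]$ of orders $d_1>\dots>d_q$. Indeed, let $u_1$ be the leading coefficient of $\lambda$, and pick a coordinate in which $u_1$ is nonzero. Choose $P_1$ so that $\lambda-P_1u_1$ vanishes in that coordinate. The difference has lower order and fewer nonzero coordinates than $\lambda$, and we continue with it.

\emph{Claim. If an $L$-space $G$ is closed under $z$ and contains \eqref{eq:split}, then $\partial^eu_j\in G_{q-1}$ for all $j$ and all $e\leqslant d_j$.}

The operators $z^eP_1$ with $0\leqslant e\leqslant d_1$ form a basis of the space of operators of order at most $d_1$. This proves the claim for $q=1$. For $q>1$, write $\partial(zP_1)=\sum_e c_e\,z^eP_1$ with $c_e\in L$. Then $c_0=d_1$, and
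\[
\partial(z\lambda)-\sum_ec_e\,z^e\lambda=\sum_{j\geqslant2}P_j'u_j\in G_1 .
\]
Here $P_j'$ has order exactly $d_j$, since its leading coefficient is that of $P_j$ times $d_j-d_1$. By induction, $\partial^eu_j\in G_{q-1}$ for $j\geqslant2$ and $e\leqslant d_j$. Then $P_1u_1\in G_{q-1}$, and the case $q=1$ completes the proof of the claim.

Let $M$ be the set of linear parts of $V$, and let $G=M\cap L[\partial]^p$. Since $1\notin V_p$, an element of $V_p$ is determined by its linear part $\lambda$; denote this element by $\widehat\lambda$. For the same reason, the elements of $V_p$ of order zero have a common zero $w_0\in L^p$.

Write a nonzero $\lambda\in G$ in the form \eqref{eq:split}. By the claim, $\widehat{\partial^eu_j}\in V_{p-1}$ for $e\leqslant d_j$. For $e<d_j$, the derivative of this element lies in $V_p$, so it equals $\widehat{\partial^{e+1}u_j}$. Therefore $\widehat\lambda=\sum_jP_j(\widehat{u_j})$, which vanishes at $w_0$. By (a), these $\widehat\lambda$ generate $V$ over $L[\Delta_{i-1}]$.
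\end{proof}

Define $n_m,b_m,\dots,n_1,b_1,n_0$, in this order, by
\[
n_i=n\prod_{l>i}(b_l+1),\qquad b_i=h+(n_i+1)^2+1 .
\]
If $n_i+1\leqslant x$ and $h+2\leqslant x$, then $n_{i-1}+1\leqslant(x-1)(x+x^2)+1\leqslant x^3$. Starting from $x=n+h+1$, we obtain
\begin{equation}\label{eq:length}
b_1+\dots+b_m+1\leqslant n_0\leqslant R.
\end{equation}
For $0\leqslant i\leqslant m$, consider the $\Delta_i$-ring
\[
A^{(i)}=\K[\partial^\alpha y_j:\ \alpha_l\leqslant b_l\text{ for all }l>i].
\]
Let $l>i$ and $f\in A^{(i)}$. Since $\delta_{l,\phi}(\partial^\alpha y_j)=\partial^\alpha(\phi\,\partial_ly_j)$, the polynomial $\delta_{l,\phi}f$ has degree at most one in the derivatives with $\alpha_l=b_l+1$, and its coefficients lie in $A^{(i)}$. Given a prime ideal of $A^{(i)}$, we use a bar for the reduction of these coefficients modulo that ideal.

\begin{definition}
A prime $\Delta_i$-ideal $\p\subset A^{(i)}$ is \emph{stable} if, for each $l>i$, the span over $\Frac(A^{(i)}/\p)$ of the polynomials $\overline{\delta_{l,\phi}f}$, for all $\phi$ and all $f\in\p$, does not contain $1$.
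\end{definition}

\begin{proposition}\label{prop:step}
Let $1\leqslant i\leqslant m$, and let $\p\subset A^{(i-1)}$ be stable. Then there is a stable $\q\subset A^{(i)}$ such that $\q\cap\K\{Y\}_h=\p\cap\K\{Y\}_h$.
\end{proposition}

\begin{proof}
Put $A=A^{(i)}$. Let $v$ be the vector of the $n_i$ derivatives in $A$ with $\alpha_1=\dots=\alpha_i=0$. Then $A$ is the ring of $\Delta_i$-polynomials in $v$. Let $A_s\subset A$ be generated by the derivatives with $\alpha_i\leqslant s$, so that $A^{(i-1)}=A_{b_i}$. For $s\leqslant b_i$, put $\p_s=\p\cap A_s$ and $E_s=\Frac(A_s/\p_s)$.

If $s<b_i$ and $f\in\p_s$, then $\delta_{i,\phi}f\in A_{s+1}$, and stability forces $\delta_{i,\phi}f\in\p_{s+1}$. In particular, $\partial_i$ induces a derivation $E_s\to E_{s+1}$ that commutes with $\Delta_{i-1}$.

\emph{Step 1: the equations in the direction $\partial_i$.} For $s<b_i$, consider the $E_s$-space
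\[
U_s=\bigl\{c\in E_s^{n_i}:\ c\cdot\overline{\partial_i^{s+1}v}\in E_s\bigr\}.
\]
Applying $\partial_i$ shows that $U_s\subseteq U_{s+1}$ if $s+1<b_i$. For $f\in\p_s$, let
\[
\lambda_f=\sum_{\theta\in\Theta_{i-1}}\overline{\frac{\partial f}{\partial(\theta\partial_i^sv)}}\;\theta\ \in E_s[\Delta_{i-1}]^{n_i}.
\]
We claim that
\begin{equation}\label{eq:top}
\lambda_f\in E_s[\Delta_{i-1}]\,U_s .
\end{equation}
Indeed, $\delta_{i,\phi}f\in\p_{s+1}$ implies $\lambda_f\bigl(\phi\,\overline{\partial_i^{s+1}v}\bigr)\in E_s$. So every element of the left module generated by the operators $\lambda_f\phi$ sends $\overline{\partial_i^{s+1}v}$ into $E_s$. By Lemma~\ref{lem:linear}(a), this module is generated by its elements of order zero, and these lie in $U_s$.

\emph{Step 2: construction of $\q$.} The $n_i+2$ numbers $h+j(n_i+1)$, where $0\leqslant j\leqslant n_i+1$, are less than $b_i$. Since $\dim U_s$ is nondecreasing and at most $n_i$, there are $s\geqslant h$ and $s'=s+n_i+1<b_i$ with $\dim U_s=\dim U_{s'}$.

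Split $v=(v',v'')$ so that the rows of a matrix $(I\,|\,C)$ form a basis of $U_s$, where $I$ is an identity matrix. These rows form a basis of $U_j$ for all $j$ with $s\leqslant j\leqslant s'$. Clearing denominators, we obtain $g\in A_s\setminus\p_s$ and a vector $\mu$ with entries in $\p_{s+1}$ such that the entries of $\mu-g\,\partial_i^{s+1}v'$ lie in $A_s[\partial_i^{s+1}v'']$.

Call the entries of $\theta\partial_i^jv''$ \emph{free} if $\theta\in\Theta_{i-1}$ and $j>s$. Modulo the $\Delta_i$-derivatives of $\mu$ that lie in $A_j$, every element of $A_j$ is congruent to a polynomial over $A_s[1/g]$ in the free derivatives that lie in $A_j$.

The images in $E_{s'}$ of the free derivatives with $j\leqslant s'$ are algebraically independent over $E_s$. Otherwise, take a relation of least degree, let $j>s$ be the largest power of $\partial_i$ among its variables, and lift it to $f\in\p_j$. Then $\lambda_f\neq0$ by minimality, and the $v'$-components of $\lambda_f$ are zero. By \eqref{eq:top}, $\lambda_f$ is a left combination of the rows of $(I\,|\,C)$, so $\lambda_f=0$. This is a contradiction.

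Let $L$ be the field of rational functions over $E_s$ in all the free derivatives. We have shown that $L$ contains $E_{s'}$. Define $\Delta_i$ on $L$ by the given maps on $E_s$ and in the natural way on the free derivatives. These derivations commute, as one checks on generators. They agree with the given $\Delta_{i-1}$ on $E_{s'}$ and with the given $\partial_i$ on $E_{s'-1}$. Let $\q$ be the kernel of the $\Delta_i$-homomorphism $A\to L$ over $\K$ that sends $v$ to $\overline v$. Then
\begin{equation}\label{eq:q}
\q\cap A_{s'}=\p_{s'},\qquad \q A[1/g]=(\Theta_i\,\p_{s+1})A[1/g].
\end{equation}
The second equality follows from the reduction modulo $\mu$ described above. The first equality shows that $\q$ and $\p$ agree on $\K\{Y\}_h$.

\emph{Step 3: stability of $\q$.} Fix $l>i$. The variables in the polynomials $\overline{\delta_{l,\phi}f}$, $f\in A$, are $\Delta_i$-derivatives of the entries of a vector $w$ of length at most $n_i$. So we may regard these polynomials as $\Delta_i$-polynomials in $w$ over $L$. For $\theta\in\Theta_i$, we have $\theta\,\overline{\delta_{l,\phi}f}=\overline{\delta_{l,\phi}\theta f}$.

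Let $V$ be the $L$-span of the $\overline{\delta_{l,\phi}f}$, for all $\phi$ and all $f\in\p_{s+1}$. It is closed under $\Delta_{i-1}$. For $j\leqslant i$, replacing $\phi$ by $t_j\phi$ multiplies the linear part of $\overline{\delta_{l,\phi}f}$ on the right by $t_j$. The space $V+\partial_iV+\dots+\partial_i^{n_i}V$ lies in the $L$-span of the $\overline{\delta_{l,\phi}f}$ with $f\in\p_{s'}$. These have coefficients in $E_{s'}$, so their span does not contain $1$, by the stability of $\p$.

By Lemma~\ref{lem:linear}(b), $V$ has a common zero $w_0$ with entries in $L$. Hence $\overline{\delta_{l,\phi}f}$ vanishes at $w_0$ for all $f\in\Theta_i\,\p_{s+1}$. By \eqref{eq:q} and the Leibniz rule, it does so for all $f\in\q$. Thus $\q$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
By \eqref{eq:length}, $\K\{Y\}_h\subseteq A^{(0)}\subseteq\K\{Y\}_{R-1}$. The generic point of $\p$ is a common zero of all $\delta_{l,\phi}f$ with $f\in\p\cap A^{(0)}$, so $\p\cap A^{(0)}$ is stable. Applying Proposition~\ref{prop:step} for $i=1,\dots,m$ gives the required prime $\Delta$-ideal of $A^{(m)}=\K\{Y\}$.
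\end{proof}

\section{Order upper bound}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $F\subseteq\K\{Y\}_h$ consist of polynomials of degree at most $d$, in which $\nu$ distinct derivatives occur. Let $B$ be given by \eqref{eq:B}. Then
\[
\{F\}\cap\K\{Y\}_h=\sqrt{(F^{(B)})}\cap\K\{Y\}_h ,
\]
and the variety defined by this ideal has degree at most $B$. In particular, $F$ is inconsistent if and only if $1\in(F^{(B)})$.
\end{theorem}

The statement is unaffected by algebraic extensions of $\K$, so we assume that $\K$ is algebraically closed. We also assume that $\nu\geqslant1$. In this section, $A=\K\{Y\}_R$, which is a polynomial ring in $N=n\binom{R+m}{m}$ variables.

We say that $f\in A$ has \emph{size} at most $a$ if it has degree at most $ad$ in the $\nu$ variables occurring in $F$ and degree at most $a$ in the other variables. Equivalently, $f$ is a section of $H^a$, where $H$ is the very ample line bundle $\mathcal O(d,1)$ on $X=\mathbb P^\nu\times\mathbb P^{N-\nu}$. The elements of $F$ have size at most $1$.

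The next lemma controls the cost of taking radicals. It uses vanishing theorems in the manner of \citet{EV}.

\begin{lemma}\label{lem:radical}
Let $\p$ be a minimal prime of an ideal of $A$ generated by polynomials of size at most $a$, where $a\geqslant 1$. Then $\p A_\p$ is generated by elements of $\p$ of size at most $3Na$.
\end{lemma}

\begin{proof}
We may assume that $\p\neq0$. The given sections of $H^a$ generate an ideal sheaf $\mathfrak a$ on $X$. Let $c$ be its log canonical threshold at $\p$, so that $0<c\leqslant N$. Let $\mathcal J=\mathcal J(\mathfrak a^c)$ be the multiplier ideal \citep[Chapter~9]{Laz}. On a log resolution, the conditions defining $\mathcal J_\p$ require vanishing to order one along a nonempty set of divisors lying over the zeros of $\mathfrak a$. So $\mathcal J_\p$ is a proper radical ideal containing $\mathfrak a_\p$, and therefore $\mathcal J_\p=\p A_\p$.

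Since $\mathfrak a\otimes H^a$ is globally generated, the Nadel vanishing theorem states that $\omega_X\otimes H^e\otimes\mathcal J$ has no higher cohomology for $e>ca$ \citep[Section~9.4]{Laz}. By Mumford's theorem on regularity \citep[Section~1.8]{Laz}, this sheaf is globally generated for $e=Na+N+1\leqslant3Na$. Since $\omega_X^{-1}$ is globally generated, so is $H^e\otimes\mathcal J$.
\end{proof}

Call a prime ideal $\q\subset A$ \emph{terminal} if $F\subseteq\p\subseteq\q$ for some differential kernel $\p$ of length $R$. By Theorem~\ref{thm:kernel},
\begin{equation}\label{eq:terminal}
\text{every terminal prime contains }\{F\}\cap\K\{Y\}_h .
\end{equation}
We cut each nonterminal prime by one new equation, as \citet{OPV} do for $m=1$. The essential point here is that the size of this equation does not depend on the prime.

\begin{lemma}\label{lem:cut}
Let $\sigma=(2N)^{2N+2}$. For every nonterminal prime $\q\subset A$, there is $g\in A\setminus\q$ of size at most $\sigma$ that lies in the ideal $(F,\q,\partial_1\q,\dots,\partial_m\q)$ of $\K\{Y\}$.
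\end{lemma}

\begin{proof}
If $F\not\subseteq\q$, take $g\in F\setminus\q$. Otherwise, let $a_j=(2N)^{2j}$, and let $I_j$ be generated by the elements of $\q$ of size at most $a_j$. The heights of the ideals $I_jA_\q$ are nondecreasing and lie between $0$ and $N$. So $I_jA_\q$ and $I_{j+1}A_\q$ have the same height for some $j\leqslant N$. Choose a prime $\p$ of this height with $I_{j+1}\subseteq\p\subseteq\q$. Then $F\subseteq\p$, and $\p$ is a minimal prime of $I_j$.

By Lemma~\ref{lem:radical}, $\p A_\p$ is generated by the entries of a vector $f$ of elements of $\p$ of size at most $3Na_j$. Let $u$ be the vector of derivatives of order exactly $R$, and write
\[
\partial_lf=J\,\partial_lu+e_l,\qquad J=\partial f/\partial u .
\]
The matrix $(J\,|\,e_l)$ has at most $N$ columns, and its entries are elements of $A$ of size at most $4Na_j$. So its minors have size at most $a_{j+1}\leqslant\sigma$. Let $\rho$ be the rank of $J$ modulo $\p$.

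Suppose that $(J\,|\,e_l)$ has rank $\rho$ modulo $\p$. Then $J\xi+e_l=0$ for some vector $\xi$ over $\Frac(A/\p)$. Consider the derivation $A\to\Frac(A/\p)$ that is induced by $\partial_l$ on $\K\{Y\}_{R-1}$ and sends $u$ to $\xi$. It vanishes on $f$ and hence on $\p$. Thus $\partial_l(\p\cap\K\{Y\}_{R-1})\subseteq\p$.

This cannot hold for all $l$, because $\q$ is not terminal. So some $(J\,|\,e_l)$ has a minor $g\notin\p$ of order $\rho+1$. Since $I_{j+1}\subseteq\p$, we have $g\notin\q$. Substituting $e_l=\partial_lf-J\,\partial_lu$ expresses $g$ as a combination of the entries of $\partial_lf$ and the minors of $J$ of order $\rho+1$. These minors lie in $\q$.
\end{proof}

The rest of the argument follows the method of multiplicity estimates of \citet{Nesterenko}. Inequality \eqref{eq:rolle} below is a version of the Rolle lemma for cycles of \citet{Binyamini}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
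For each nonterminal prime $\q$, fix $g_\q$ as in Lemma~\ref{lem:cut}. Let $\operatorname{div}(g_\q)$ be its divisor on the affine variety $V(\q)$. Let $Z_0$ be the cycle $\mathbb A^N$. Obtain $Z_{j+1}$ from $Z_j$ by deleting the terminal components and replacing each other component $V(\q)$ by $\operatorname{div}(g_\q)$, keeping multiplicities. Then $Z_j$ has codimension $j$, and $Z_{N+1}=0$.

Let $\deg_H$ denote the degree with respect to $H$ of the closure in $X$. It bounds the usual degree and the multiplicity at any point. We have $\deg_HZ_0=\binom N\nu d^\nu$ and $\deg_HZ_{j+1}\leqslant\sigma\deg_HZ_j$. Using $2N\leqslant 2^N$ and $N\leqslant(R+1)^{m+1}$, we get
\begin{equation}\label{eq:total}
\sum_j\deg_HZ_j\leqslant2^{N+1}\sigma^Nd^\nu\leqslant2^{6N^3}d^\nu\leqslant2^{(R+1)^{7m}}d^\nu=B .
\end{equation}

\emph{Claim. Every $\K$-algebra homomorphism $\psi\colon\K\{Y\}\to\K$ that vanishes on $F^{(B)}$ vanishes on a terminal prime occurring in some $Z_j$.}

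The claim, \eqref{eq:terminal}, and Hilbert's Nullstellensatz give the equality of ideals in the theorem. They also show that the variety of $\{F\}\cap\K\{Y\}_h$ is the union of the closures of the projections of the terminal components of the $Z_j$. Linear projections do not increase the degree, so the degree bound follows from \eqref{eq:total}.

To prove the claim, let $\mathcal O=\K(c_1,\dots,c_m)[[\tau]]$, where the $c_l$ are indeterminates. Consider the Taylor homomorphism
\[
T\colon\K\{Y\}\to\mathcal O,\qquad T(f)=\sum_\alpha\psi(\partial^\alpha f)\,\frac{c^\alpha\tau^{|\alpha|}}{\alpha!}.
\]
We have $\ord_\tau T(\partial_lf)\geqslant\ord_\tau T(f)-1$ for all $f$, and $T(F)\subseteq(\tau^{B+1})$.

Regard $\mathcal O$ as a $\K$-algebra through $T$. Let $\mathcal A$ be the localization of $\mathcal O\otimes_\K A$ at the maximal ideal generated by $\tau$ and the elements $u-T(u)$, where $u$ runs over the variables of $A$. Let $I\subset\mathcal A$ be generated by $\tau^{B+1}$ and the elements $u-T(u)$. Then $\mathcal A/I=\mathcal O/(\tau^{B+1})$, and the map $A\to\mathcal A/I$ is induced by $T$.

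For a prime $\q\subset A$, the ring $M=\mathcal A/\q\mathcal A$ is zero if $\psi(\q)\neq0$, and it has dimension $\dim V(\q)+1$ otherwise. Let $e(\q)$ be the Samuel multiplicity $e(I;M)$, and extend $e$ to cycles by linearity. Since $I$ is generated by a regular sequence, $e(Z_0)=B+1$. We show that, for nonterminal $\q$,
\begin{equation}\label{eq:rolle}
e(\q)\leqslant\deg_HV(\q)+e(\operatorname{div}(g_\q)).
\end{equation}

We may assume that $M\neq0$. Write $g=g_\q$. By Lemma~\ref{lem:cut}, $\tau T(g)$ lies in the ideal of $\mathcal O$ generated by $\tau^{B+1}$ and $T(\q)$. Hence $\tau g\in IM$. The ring $M$ is flat over $\mathcal O$ and over $A/\q$, so $\tau$ and $g$ are not zero divisors in $M$. Since $\tau g\,I^jM\subseteq I^{j+1}M$, we have
\[
\operatorname{length}\bigl(M/(I^{j+1},\tau g)M\bigr)\geqslant\operatorname{length}(M/I^{j+1}M)-\operatorname{length}(M/I^jM).
\]
Comparing leading terms and using the additivity of multiplicities gives
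\[
e(I;M)\leqslant e(I;M/\tau gM)=e(I;M/\tau M)+e(I;M/gM).
\]
The first summand is the multiplicity of $V(\q)$ at the point $\psi$, which is at most $\deg_HV(\q)$. The second summand is $e(\operatorname{div}(g))$. To see this, filter $A/(\q,g)$ by quotients $A/\q'$ with $\q'$ prime, and use that $\mathcal A$ is flat over $A$. This proves \eqref{eq:rolle}.

If the claim failed, then $e$ would vanish on all terminal components. We would then have $e(Z_j)\leqslant\deg_HZ_j+e(Z_{j+1})$ for all $j$. Summing and using \eqref{eq:total} would give $B+1\leqslant B$.
\end{proof}

\begin{remark}\label{rem:d}
The system $y_1^d,\ y_1-y_2^d,\ \dots,\ y_{n-1}-y_n^d,\ 1-\partial_1y_n$ needs $d^n=d^{\nu-1}$ differentiations \citep[Example~4.1]{GKO}. So the exponent of $d$ in \eqref{eq:B} cannot be lowered below $\nu-1$.
\end{remark}

\section{Order lower bound}\label{sec:lower}

This section shows that the first factor in \eqref{eq:B} has to be triple-exponential.

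\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ with the following property. Let $m\geqslant C$, $n\geqslant Cm$, $h\geqslant1$, and
\[
B_0=2^{(n+h)^{2^{m/3-C}}}.
\]
Then there are systems $F,F'\subset\Q\{Y\}_h$ of degree at most $2$ such that:
\begin{enumerate}
\item[(a)] $F$ is inconsistent, but $1\notin(F^{(j)})$ for $j\leqslant B_0$;
\item[(b)] the variety of $\{F'\}\cap\Q\{Y\}_h$ has at least $B_0$ irreducible components.
\end{enumerate}
\end{theorem}

The idea is to force an unknown to be a polynomial of double-exponential degree. Its values at the integers then serve as a long list of algebraic unknowns.

We pair each derivation with an unknown $x$, called its \emph{coordinate}, and we denote the derivation by $\partial_x$. All our systems include the equations $\partial_xx=1$, and $\partial_xx'=0$ for distinct coordinates $x,x'$. Let $X$ be a set of coordinates. In a differential field containing a solution, we call an element $u$ \emph{$(X,M)$-bounded} if $\partial_x^Mu=0$ for all $x\in X$. The elements of $X$ are algebraically independent over the field $C_X$ of common constants of the $\partial_x$, $x\in X$. The $(X,M)$-bounded elements are exactly the elements of $C_X[X]$ of degree less than $M$ in each variable.

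Several boundedness conditions can be \emph{merged} into one, at the cost of a new coordinate $t$. Namely, if $\partial_tu_j=0$ for all $j$, then $\sum_ju_jt^j$ is $(X,M)$-bounded if and only if every $u_j$ is. Also, any polynomial expression can be computed by quadratic equations in auxiliary unknowns. We use this without further comment.

As in the construction of \citet{MM}, we square a bound repeatedly, using a constant number of new variables each time. Here the squaring is done by Kronecker substitution.

\begin{lemma}\label{lem:bounded}
Let $k\geqslant0$, $\ell\geqslant1$, $|X|\leqslant3$, and $M=(\ell h)^{2^k}$. There is a system over $\Q$ of order at most $h$ and degree at most $2$, with $3k$ auxiliary coordinates and $O(k+\ell)$ unknowns, one of which is $u$, such that:
\begin{enumerate}
\item[(i)] in every solution, $u$ is $(X,M)$-bounded;
\item[(ii)] every $(X,M)$-bounded polynomial $u$ over $\Q$ in the non-auxiliary coordinates extends to a solution consisting of polynomials over $\Q$ in the coordinates.
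\end{enumerate}
The system can be constructed in time polynomial in $k$, $\ell$, $h$, and the number of coordinates.
\end{lemma}

\begin{proof}
For $k=0$, write each equation $\partial_x^{\ell h}u=0$ as a chain of $\ell$ equations of order $h$.

Let $k>0$ and $M'=(\ell h)^{2^{k-1}}$. All the numbers $(\ell h)^{2^j}$ are represented by one chain of unknowns, each the square of the previous one. Take two new coordinates $X'=\{x',x''\}$. For each $x\in X$, take new unknowns $z,U,P,Q$. Impose that $\partial_{x'}$ and $\partial_{x''}$ annihilate $u$ and $z$, and that
\[
x\,\partial_xz=M'z,\qquad\partial_xU=0,\qquad U-u=(x'-x)P+(x''-z)Q .
\]
Require all the unknowns $U,P,Q$ to be $(X',M')$-bounded. After merging, this takes one application of the lemma for $k-1$. We have added three coordinates and $O(1)$ unknowns.

In any solution, the last equation is an identity in $C_{X'}[x',x'']$. Substituting $x'=x$ and $x''=z$ gives
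\[
u=\sum_{a,b<M'}U_{ab}\,x^az^b,\qquad\partial_xU_{ab}=0 .
\]
Moreover, $z=cx^{M'}$ with $\partial_xc=0$. Since $M=(M')^2$, we get $\partial_x^Mu=0$. This proves (i).

For (ii), take $z=x^{M'}$. Obtain $U(x',x'')$ from $u$ by replacing each $x^{a+M'b}$, where $a,b<M'$, with $(x')^a(x'')^b$. Then take
\[
P=\frac{U(x',x'')-U(x,x'')}{x'-x},\qquad Q=\frac{U(x,x'')-U(x,z)}{x''-z}.
\]
These are $(X',M')$-bounded polynomials, and the induction hypothesis applies.
\end{proof}

From now on, $X=\{x_1,x_2,x_3\}$, and \emph{bounded} means $(X,M)$-bounded. By merging and Lemma~\ref{lem:bounded}, we may declare any fixed number of unknowns to be bounded, using $3k+4$ coordinates in all. We need three constructions.

\begin{enumerate}
\item \emph{Membership.} We write $f\in(g_1,\dots,g_j)$ for the equation $f=\sum Q_ig_i$ with new bounded unknowns $Q_i$.

\item \emph{Shift.} Let $p=p(x_1,x_2)$ be bounded, where the notation means that $\partial_{x_3}p=0$ is imposed. Take bounded unknowns $\tilde p(x_3,x_2)$ and $p^+(x_1,x_2)$ with
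\[
\tilde p-p\in(x_3-x_1),\qquad\tilde p-p^+\in(x_3-x_1-1).
\]
These equations force $p^+=p(x_1+1,x_2)$. They can be satisfied whenever $p$ has total degree less than $M$ in $X$. Shifts in $x_2$ are obtained in the same way.

\item \emph{Integer points.} Let $1\leqslant r<M$ and $x\in\{x_1,x_2\}$. Take a bounded unknown $Z_r(x)$ with
\[
(x+1)Z_r(x)=(x+1-r)Z_r(x+1).
\]
Substituting $x=r-1,\dots,0$ in turn shows that $Z_r$ vanishes at these points. The polynomial $\prod_{j=0}^{r-1}(x-j)$ satisfies the equation, and we use it whenever we construct a solution.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\ell\geqslant2$, $r=M-1$, and $x=x_1$. Take one more coordinate $s$ and a bounded unknown $p(x)$. Let $F$ be the system expressing
\[
p(x+1)-p(x)^2\in(Z_r(x)),\qquad p-s\in(x),\qquad p\in(x-r).
\]
In a solution, $p(0)=s$ and $p(j+1)=p(j)^2$ for $0\leqslant j<r$. So $s^{2^r}=p(r)=0$, which contradicts $\partial_ss=1$. Thus $F$ is inconsistent.

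Now let $p\in\Q[s][x]$ be the polynomial of degree at most $r$ with $p(j)=s^{2^j}$ for $0\leqslant j\leqslant r$. In the last condition, take the cofactor $(p-p(r))/(x-r)$. The other cofactors are exact quotients of degree at most $r$. By Lemma~\ref{lem:bounded}(ii), we obtain polynomial values of all the unknowns at which one element of $F$ equals $s^{2^r}$ and all the others vanish. The derivatives of these values at the origin form a zero of $F^{(2^r-1)}$. So $1\notin(F^{(2^r-1)})$.

Let $F'$ be the system expressing
\[
p^2-p\in(Z_r(x)),\qquad p\in(x-r).
\]
In a solution, $p$ has degree at most $r$, vanishes at $r$, and takes the value $0$ or $1$ at each of $0,\dots,r-1$. There are $2^r$ such polynomials. They all lie in $\Q[x]$, and each occurs in a solution. So the closure of the projection of the variety in (b) to the $(x,p)$-plane is a union of $2^r$ distinct graphs. Hence that variety has at least $2^r$ components.

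Both systems use at most $3k+5$ derivations and $C_0(k+\ell)$ unknowns, where $C_0$ is an absolute constant. Unused derivations and unknowns do not affect the conclusions. For $C$ large enough, we can take $k=\lfloor(m-5)/3\rfloor$ and $\ell=\lfloor n/(2C_0)\rfloor\geqslant2$. Then $n+h\leqslant(\ell h)^{C_1}$ for an absolute constant $C_1$. Since $r=(\ell h)^{2^k}-1$, we have $2^r-1\geqslant B_0$ after enlarging $C$.
\end{proof}

\section{Complexity of the consistency problem}\label{sec:complexity}

The input of the \emph{consistency problem} consists of $m$, $n$, and a finite set $F\subset\Q\{Y\}$. The question is whether $F$ is consistent.

\begin{theorem}\label{thm:complexity}
The consistency problem is decidable in triple-exponential space. It is $2$-NEXPTIME-hard under polynomial-time reductions, even for systems of order one and degree two.
\end{theorem}

\begin{proof}
The polynomial system $F^{(B)}$ has size triple-exponential in the size of the input. Solvability of polynomial systems over $\mathbb C$ is decidable in polynomial space \citep{Canny}. So the first statement follows from Theorem~\ref{thm:upper}.

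For the second statement, we use the following tiling problem. The input is $q$ and $j$ in unary, together with relations $\mathcal H,\mathcal V\subseteq\{1,\dots,q\}^2$. Put $r=2^{2^j}$. The question is whether there is a map $\{0,\dots,r-1\}^2\to\{1,\dots,q\}$ that has the value $1$ at the origin, has horizontally adjacent values in $\mathcal H$, and has vertically adjacent values in $\mathcal V$. This problem is $2$-NEXPTIME-complete, by the standard encoding of computations as tilings \citep{vEB}.

Take $h=1$ and $\ell=2$. Choose $k$, of polynomial size, so that $M=2^{2^k}\geqslant2q^2r$. For a bounded unknown $p(x_1,x_2)$, impose
\begin{gather*}
p-1\in(x_1,x_2),\qquad\prod_{a=1}^q(p-a)\in\bigl(Z_r(x_1),Z_r(x_2)\bigr),\\
\prod_{(a,b)\in\mathcal H}\bigl(p-a+q\,(p(x_1+1,x_2)-b)\bigr)\in\bigl(Z_{r-1}(x_1),Z_r(x_2)\bigr),\\
\prod_{(a,b)\in\mathcal V}\bigl(p-a+q\,(p(x_1,x_2+1)-b)\bigr)\in\bigl(Z_r(x_1),Z_{r-1}(x_2)\bigr).
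\end{gather*}
The number $r$ is represented by repeated squaring. The products are computed by auxiliary unknowns, which need not be declared bounded. The resulting system has order one and degree two, and it can be constructed in polynomial time.

In any solution, $p(0,0)=1$, and the values of $p$ on the grid lie in $\{1,\dots,q\}$. For $a,a',b,b'$ in this set, $a'-a+q(b'-b)=0$ only if $(a',b')=(a,b)$. So the values of $p$ form a tiling.

Conversely, interpolate a tiling by $p\in\Q[x_1,x_2]$ of degree less than $r$ in each variable. Each left-hand side above has total degree less than $2q^2r$ and vanishes on the corresponding grid. Division by the monic univariate generators on the right leaves remainder zero and gives cofactors of total degree less than $M$. By Lemma~\ref{lem:bounded}(ii), the system has a solution.
\end{proof}

\end{document}
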